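\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\mm}{\mathsf m}

\begin{document}

\title[]{Functional equations of Dirichlet series \\ with regular frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We determine the exponents $\alpha,\beta$ for which two general Dirichlet series, with frequencies regularly distributed like $n^\alpha$ and $n^\beta$, can be linked by a functional equation of degree $d$. This happens exactly when $\alpha+\beta\leq d$, or when the exponents are $d$ and $d/l$ with $l\in\NN$. The new part is the non-existence for $\alpha+\beta>d$. It holds for arbitrary $\Gamma$-factors and, if $\alpha,\beta\neq d$, it persists when each frequency is moved by a small fixed fraction of the spacing. As a consequence, every summation formula with nodes $\pm An^\alpha$ and $\pm Bn^\beta$, $\alpha+\beta>1$, comes from Poisson's formula.

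\bigskip
\centerline{Contents}

1. Introduction

2. Definitions and basic tools

3. Outline of the proof

4. Wave packets

5. Commutators

6. An uncertainty principle

7. Conclusion of the proofs

References

\section{Introduction}

A functional equation of Riemann type forces the frequencies of a Dirichlet series to be fairly dense. Suppose that
\begin{equation}\label{1-1}
F(s)=\sum_{n=1}^\infty \frac{a_n}{\la_n^s} \qquad\text{and}\qquad G(s)=\sum_{m=1}^\infty \frac{b_m}{\mu_m^s}
\end{equation}
form a {\it pair of degree $d$}, that is, an equation of degree $d$ takes $F(s)$ to $G(1-s)$; see Section 2 for the precise definition. Suppose also that $\la_n$ and $\mu_m$ grow like $n^\alpha$ and $m^\beta$. The problem of deciding which frequencies can occur goes back to Bochner-Chandrasekharan \cite{BC}, Chandrasekharan-Mandelbrojt \cite{CM} and Kahane-Mandelbrojt \cite{KM}. Their work, together with that of Richert \cite{Ri} and Bochner \cite{Bo} on multiple $\Gamma$-factors, leads essentially to the restrictions $\alpha\leq d$ and $\beta\leq d$. For ordinary Dirichlet series this is the absence of degrees $0<d<1$; see also Conrey-Ghosh \cite{CG}. A further restriction was found by Kaczorowski-Perelli \cite{KP5},\cite{KP7}, who proved that the extended Selberg class $\mathcal S^\sharp$ has no elements of degree $1<d<2$. Their theorem was extended to more general archimedean factors by Balasubramanian-Raghunathan \cite{BR} and Oliver \cite{Ol}. These extensions again concern integer frequencies, and the method rests on the exact identity $e^{2\pi in}=1$.

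For Riemann's own equation the problem is that of finding summation formulae, or crystalline measures in the sense of Meyer \cite{Me}. Uniformly discrete nodes give only formulae of Poisson type, by a theorem of Lev-Olevskii \cite{LO}, whereas square roots carry the formulae of Guinand \cite{Gu} and Radchenko-Viazovska \cite{RV}. The nodes $\pm n^\alpha$, $\pm n^\beta$ were studied by Ramos-Sousa \cite{RS} and Kulikov-Nazarov-Sodin \cite{KNS}. It follows from \cite{KNS} that they carry a summation formula if $\alpha+\beta<1$, and that for $\alpha+\beta>1$ the space of such formulae has finite dimension. To our knowledge it was not known in general whether this space is zero.

Here we settle the whole range $\alpha+\beta>d$ for regularly distributed frequencies, in every degree and for every $\Gamma$-factor. For instance, we show that there is no summation formula with nodes $\pm n^{3/4}$ on one side and $\pm n^{1/3}$ on the other, and that no nonzero series
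\[
\sum_{n=1}^\infty \frac{a_n}{(n+\delta_n)^s}, \qquad |\delta_n|\leq \frac1{128},
\]
is reflected into a series of the same kind by an equation of degree $3/2$.

To state the results we need a notion of regularity. A {\it gauge of exponent} $\alpha>0$ is a positive smooth function $\varphi$ on a half-line $(x_0,\infty)$ such that
\begin{equation}\label{1-2}
\varphi(Xe^y)/\varphi(X)\longrightarrow e^{y/\alpha} \qquad (X\to\infty)
\end{equation}
locally uniformly in $y$, together with all derivatives in $y$. Examples are $Ax^{1/\alpha}(\log x)^B+C$ with $A>0$, and the inverse function of a polynomial of degree $\alpha$ with positive leading coefficient. A sequence $(\la_n)$ is {\it $\eta$-regular of exponent $\alpha$} if there are such a gauge and integers $j_1<j_2<\cdots$ with
\[
|\varphi(\la_n)-j_n|\leq\eta \qquad\text{for all large $n$.}
\]
It is {\it regular of exponent $\alpha$} if the left hand side is $\ll\la_n^{-c}$ for some $c>0$. The integers $j_n$ need not be consecutive, so both properties pass to subsequences.

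\medskip
{\bf Theorem 1.1.} {\sl Let $\alpha,\beta,d>0$. There exists a nontrivial pair of degree $d$ whose frequencies are regular of exponents $\alpha$ and $\beta$ if and only if

(i) $\alpha+\beta\leq d$, or

(ii) one of $\alpha,\beta$ equals $d$ and the other equals $d/l$ for some $l\in\NN$.}

\medskip
Existence is not new: in case (i) it follows from \cite{KNS}, and in case (ii) from the Riemann zeta function. Our contribution is the converse, which away from the lines $\alpha=d$ and $\beta=d$ holds in the following stable form.

\medskip
{\bf Theorem 1.2.} {\sl Let $\alpha,\beta,d>0$ with $\alpha+\beta>d$ and $\alpha,\beta\neq d$, and put
\begin{equation}\label{1-3}
k=1+\Big\lfloor \frac{\min(\alpha,\beta)}{\alpha+\beta-d}\Big\rfloor, \qquad \eta=2^{-k-4}.
\end{equation}
Then every pair of degree $d$ whose frequencies are $\eta$-regular of exponents $\alpha$ and $\beta$ is trivial.}

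\medskip
The first consequence concerns lacunary $L$-functions. Its case $c=1$ is the theorem of \cite{KP7}, which we do not use.

\medskip
{\bf Corollary 1.1.} {\sl Let $F\in\mathcal S^\sharp$ have degree $d>0$, and let $c\geq1$. Suppose that the coefficients of $F$ are supported on the numbers $\lfloor n^c\rfloor$, or on the values at $n\in\NN$ of a real polynomial of degree $c$. Then $c\leq d/2$ or $c=d$.}

\medskip
By a {\it summation formula} in $\RR^N$ we mean a nonzero, locally finite complex measure $\mm$ which is a tempered distribution and whose Fourier transform $\widehat\mm$ is again a locally finite measure.

\medskip
{\bf Corollary 1.2.} {\sl Let $N\geq1$, $\alpha+\beta>1$ and $\alpha,\beta\neq1$. Let $(r_j)$ and $(r_j')$ be $\eta$-regular of exponents $\alpha$ and $\beta$, with $\eta$ given by \eqref{1-3} for $d=1$. Then no summation formula in $\RR^N$ has $\mm$ supported on the origin and the spheres $|x|=r_j$, and $\widehat\mm$ supported on the origin and the spheres $|\xi|=r_j'$.}

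\medskip
{\bf Corollary 1.3.} {\sl Let $A,B,\alpha,\beta>0$ with $\alpha\geq\beta$ and $\alpha+\beta>1$. There is a summation formula in $\RR$ with $\mm$ supported on $\{\pm Aj^\alpha\}_{j\geq0}$ and $\widehat\mm$ supported on $\{\pm Bj^\beta\}_{j\geq0}$ if and only if
\[
\alpha=1, \qquad 1/\beta\in\NN \qquad\text{and}\qquad (AB)^{-1/\beta}\in\NN.
\]
In that case $\widehat\mm$ is a finite linear combination of translates of a Dirac comb.}

\medskip
The idea of playing the periodicity of the exponential against the functional equation, over and over again, is due to Kaczorowski-Perelli \cite{KP7}, who apply it to nonlinear twists. We carry it out in mean square, which is why perturbed frequencies can be allowed. There are three ingredients.

(a) The regularity of the two sets of frequencies makes a smooth piece of $F$ almost invariant under two unitary operators.

(b) If $\alpha+\beta>d$, both operators quantize maps close to the identity. Their iterated commutators therefore shrink, as in Zassenhaus' lemma on discrete groups \cite{Za}, and their leading terms can be computed.

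(c) At a suitable height the $k$-th commutator is close to $-1$ on that piece of $F$. In view of (a), the piece must be negligible.

Section 3 describes these steps in more detail. We end with two remarks on the scope of the results.

\medskip
{\bf Remark 1.1.} The order of growth of the frequencies is not enough for Theorem 1.2. The series $\zeta(ds-\frac{d-1}2)$ has degree $d$, and its frequencies $n^d$ are $\frac12$-regular of every exponent $\alpha\leq d$. Thus the theorem is false with $\eta=\frac12$. We do not know the best value of $\eta$. \qed

\medskip
{\bf Remark 1.2.} Theorem 1.1 classifies exponents. On the line $\alpha+\beta=d$ the existence of a pair with {\it prescribed} frequencies depends on finer data, as Hecke's theory \cite{He} already shows. We do not address that question. \qed

\section{Definitions and basic tools}

{\bf 2.1. Pairs.} As usual $s=\sigma+it$, and $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\dd x$. A {\it $\gamma$-factor of degree $d$} is a function
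\[
\gamma(s)=CQ^s\prod_{j=1}^r\Gamma(c_js+c_j')^{e_j}, \qquad 2\sum_{j=1}^re_jc_j=d,
\]
with $C\neq0$, $Q>0$, $c_j>0$, $c_j'\in\CC$ and $e_j=\pm1$. We always assume that $d>0$. In \eqref{1-1} the frequencies are positive and increase strictly to infinity, the coefficients may vanish, and both series converge absolutely in some right half-plane.

We call $(F,G)$ a {\it pair of degree $d$} if there are $t_0>0$ and $\gamma$-factors $\gamma_1,\gamma_2$ of degree $d$ with the following properties. The function $F$ extends holomorphically to $t\geq t_0$; in each half-strip $\sigma_1\leq\sigma\leq\sigma_2$, $t\geq t_0$ it is $\ll\exp(t^c)$ for some $c$; and
\begin{equation}\label{2-1}
\gamma_1(s)F(s)=\gamma_2(1-s)G(1-s)
\end{equation}
when $t\geq t_0$ and $-\sigma$ is large. The pair is {\it trivial} if all $a_n$ and $b_m$ vanish. We take $t_0$ so large that $H(s)=\gamma_2(1-s)/\gamma_1(s)$ has no zeros or poles in $t\geq t_0$, and we continue $G$ by means of \eqref{2-1}.

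Write $\overline F(s)=\overline{F(\overline s)}$. Every $F\in\mathcal S^\sharp$ of degree $d$ gives a nontrivial pair $(F,\overline F)$. Two operations produce new pairs from $(F,G)$. First, $(\overline G,\overline F)$ is a pair of the same degree, so the two sets of frequencies may be {\it interchanged}. Second, for $c>0$ the {\it dilated} pair $\big(F(cs),G(cs+1-c)\big)$ has degree $cd$ and frequencies $\la_n^c$, $\mu_m^c$.

By Stirling's formula there is $q>0$ such that
\begin{equation}\label{2-2}
\frac{H'}{H}(s)=-d\log(-is)-\log q+O\Big(\frac1{|s|}\Big) \qquad (|\sigma|\leq t,\ t\geq t_0).
\end{equation}
Hence $\log|H(it)|\ll\log t$ and $|H(\sigma+it)|\asymp|H(it)|t^{-d\sigma}$ for bounded $\sigma$ and large $t$. By the Phragm\'en-Lindel\"of principle, $F$ has polynomial growth in the above half-strips.

For a gauge of exponent $\alpha$, \eqref{1-2} gives
\begin{equation}\label{2-3}
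x\varphi'(x)\sim\varphi(x)/\alpha \qquad\text{and}\qquad \varphi(x)=x^{1/\alpha+o(1)}.
\end{equation}

\medskip
{\bf 2.2. Operators.} In Sections 4--6 we work with a parameter $X\to\infty$ and a height $T=T(X)\to\infty$. Implied constants may depend on all fixed data, but not on $X$ or $T$. The letter $L$ denotes an arbitrarily large fixed number, and $\|\cdot\|$ is the norm in $L^2(\RR,\dd\tau)$ or the operator norm.

For $f\in L^2(\RR)$ put $\widetilde f(y)=\int f(\tau)e^{iT\tau y}\dd\tau$, so that $\|f\|^2=\frac T{2\pi}\int|\widetilde f(y)|^2\dd y$. For a bounded function $p$, let $p(D)$ be the operator which multiplies $\widetilde f(y)$ by $p(y)$.

A {\it symbol} is a family of smooth functions $p(\tau,y)$ on $\RR^2$, depending on $X$, such that $p$ and each of its derivatives is bounded uniformly in $\tau,y,X$. Its Weyl quantization is
\[
\Op(p)f(\tau)=\frac T{2\pi}\iint e^{-iT(\tau-\tau')y}\,p\Big(\frac{\tau+\tau'}2,y\Big)f(\tau')\dd\tau'\dd y.
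\]
This is $p(D)$ if $p$ depends only on $y$, and multiplication by $p$ if $p$ depends only on $\tau$. We need the following standard facts; see Theorems 4.18 and 4.23 of Zworski \cite{Zw}, with $h=1/T$ and $\xi=-y$. For symbols $p,p_*$ we have
\begin{equation}\label{2-4}
\|\Op(p)\|\leq C_0\sup|p|+O(T^{-1/2})
\end{equation}
with an absolute constant $C_0$, and
\begin{equation}\label{2-5}
\begin{split}
\Op(p)\Op(p_*)&=\Op(pp_*+T^{-1}r_1),\\
iT[\Op(p),\Op(p_*)]&=\Op(\partial_\tau p\,\partial_yp_*-\partial_yp\,\partial_\tau p_*+T^{-1}r_2)
\end{split}
\end{equation}
with certain symbols $r_1,r_2$.

\section{Outline of the proof}

In Section 4 we consider the part $w$ of the series $F(it)$ in which $\la_n$ is close to $X$ and $t=T\tau$ is close to $T$. The functional equation expresses $w$, up to an explicit oscillating factor, through the frequencies $\mu_m$ close to $Y=qT^d/X$. Thus $w$ has two expansions in wave packets. We also show that the pair is trivial if $w$ is negligible at a height $T$ large enough to separate the $\la_n$ near $X$.

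Let $\varphi$ and $\psi$ be the gauges of the two sequences. Multiplication by $e^{2\pi i\varphi(\la)}$ in the first expansion, and by $e^{2\pi i\psi(\mu)}$ in the second, defines unitary operators $E_1$ and $E_2$ which move $w$ by at most about $2\pi\eta\|w\|$. They have the form $E_1=\exp(iTuP_1)$ and $E_2=\exp(iTvP_2)$, where
\[
u=2\pi\varphi(X)/T, \qquad v=2\pi\psi(Y)/T,
\]
and the symbols of $P_1$ and $P_2$ are essentially $e^{y/\alpha}$ and $\tau^{d/\beta}e^{-y/\beta}$. Since $u^\alpha v^\beta=T^{d-\alpha-\beta+o(1)}$, the condition $\alpha+\beta>d$ is what allows $u$ and $v$ to be small simultaneously.

In Section 5 we prove that the $k$-fold commutator of $E_1$ with $E_2$ is then close to $\exp(iTu^kvR)$, where $R$ is the corresponding bracket of $P_1$ and $P_2$. Each bracket with $P_1$ differentiates $\tau^{d/\beta}$ once, so the symbol of $R$ does not vanish if $d/\beta\notin\NN$. In Section 6 we adjust $Tu^kv$ so that the commutator nearly changes the sign of $w$, and deduce that $w$ is negligible. The parameters are chosen in Section 7, where the corollaries are also derived.

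\section{Wave packets}

Let $(F,G)$ be a pair of degree $d$. Fix $\rho>0$ with $\rho+d|\log(1-\rho)|\leq1/2$, and functions $W\in C_c^\infty(-\rho,\rho)$ and $\omega\in C_c^\infty(1-\rho,1+\rho)$ with $W(0)=\int\omega=1$. Fix also a real $\Theta\in C_c^\infty(\RR)$ equal to $d(\tau\log\tau-\tau)$ on $[1/2,2]$. We assume that
\begin{equation}\label{4-1}
X\leq T^{O(1)},
\end{equation}
and write
\[
Y=qT^d/X, \qquad y_n=\log(\la_n/X), \qquad y_m'=\log(\mu_m/Y).
\]
The central object is
\begin{equation}\label{4-2}
w(\tau)=\omega(\tau)\sum_na_nW(y_n)e^{-iT\tau y_n}.
\end{equation}
A {\it packet sum with centres} $z_j\in\RR$ is a finite sum $\sum_jC_jf_j(\tau)e^{-iT\tau z_j}$, where $\sum|C_j|\leq T^{O(1)}$ and the $f_j$ are smooth, supported in $[1/2,2]$, and satisfy $f_j^{(l)}\ll_l1$ for every $l\geq0$, uniformly in $j$. Thus $w$ is a packet sum whose centres are the $y_n$ with $|y_n|\leq\rho$. The functional equation gives a second expansion.

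\medskip
{\bf Lemma 4.1.} {\sl For every $L$, the function $e^{iT\Theta}w$ differs by $O(T^{-L})$ in norm from a packet sum whose centres are the points $-y_m'$ with $|y_m'|\leq1/2$.}

\medskip
{\it Proof.} Let $\mathcal N\subset\CC$ be the set of points at distance at most $1/8$ from $[1/2,2]$. For $\tau\in\mathcal N$ and $|z|\leq\sqrt T$ define
\[
r(\tau)=H(iT\tau)(qT^d)^{iT\tau}e^{iTd(\tau\log\tau-\tau)}, \qquad K(z,\tau)=(qT^d\tau^d)^z\,\frac{H(iT\tau+z)}{H(iT\tau)}.
\]
By \eqref{2-2} we have $r'/r\ll1$ and $\partial_zK/K\ll(1+|z|)/T$. Hence $r(\tau)/r(1)$ and $K(z,\tau)$ are holomorphic and bounded, while $|r(1)|=|H(iT)|\leq T^{O(1)}$. By Cauchy's inequalities, for fixed $J$,
\begin{equation}\label{4-3}
K(z,\tau)=\sum_{j<J}K_j(\tau)z^j+O(T^{-J/4}) \qquad (|z|\leq2T^{1/4}),
\end{equation}
and the functions $K_j$ and $r/r(1)$ are bounded on $[1/2,2]$ together with each of their derivatives.

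Let $W^*(z)=\int W(y)e^{zy}\dd y$. This is entire and decays rapidly in vertical strips, and on any vertical line
\begin{equation}\label{4-4}
\frac1{2\pi i}\int W^*(z)z^je^{-zy}\dd z=(-1)^jW^{(j)}(y).
\end{equation}
Choose $\sigma_0>0$ such that both series in \eqref{1-1} converge absolutely for $\sigma\geq\sigma_0$. For $\tau\in[1/2,2]$ and $t=T\tau$, the sum over $n$ in \eqref{4-2} equals
\[
\frac1{2\pi i}\int_{(\sigma_0)}W^*(z)X^{it+z}F(it+z)\dd z.
\]
We truncate at $|\Im z|=T^{1/4}$ and move the remaining segment to $\Re z=-\sigma_0$. By \eqref{4-1} and the polynomial growth of $F$, the error is $O(T^{-L})$. On the new segment, \eqref{2-1} and the identity $X\mu_m=qT^de^{y_m'}$ give
\[
X^{it+z}F(it+z)=e^{-iT\Theta(\tau)}r(\tau)K(z,\tau)\sum_m\frac{b_m}{\mu_m}\,e^{iT\tau y_m'}e^{-z(d\log\tau-y_m')}.
\]
The sum of the absolute values of the terms of this series is $\ll Y^{\sigma_0}\ll T^{d\sigma_0}$. Hence, if $J$ is large in terms of $L$, we may replace $K$ by the polynomial in \eqref{4-3} and restore the whole line of integration, with a further error $O(T^{-L})$. By \eqref{4-4} we obtain, uniformly on the support of $\omega$,
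\[
e^{iT\Theta(\tau)}w(\tau)=\sum_m\frac{r(1)b_m}{\mu_m}f_m(\tau)e^{iT\tau y_m'}+O(T^{-L}),
\]
where
\[
f_m(\tau)=\omega(\tau)\frac{r(\tau)}{r(1)}\sum_{j<J}(-1)^jK_j(\tau)W^{(j)}(d\log\tau-y_m').
\]
By the choice of $\rho$, $f_m$ vanishes unless $|y_m'|\leq1/2$. Over these $m$ we have $\sum|b_m|/\mu_m\ll Y^{\sigma_0}$, and the lemma follows. \qed

\medskip
{\bf Lemma 4.2.} {\sl Let $f$ be a packet sum with centres $z_j$, and fix $\delta>0$. Suppose that $|p(y)|\leq2$ for all $y$, and that $|p(y)|\leq\ep$ whenever $|y-z_j|\leq T^{\delta-1}$ for some $j$. Then for every $L$}
\[
\|p(D)f\|\leq\ep\|f\|+O(T^{-L}).
\]

{\it Proof.} Partial integration gives $\widetilde f(y)\ll_J\sum_j|C_j|(1+T|y-z_j|)^{-J}$ for every $J$. So the $L^2$-norm of $\widetilde f$ outside the intervals $|y-z_j|\leq T^{\delta-1}$ is smaller than any fixed power of $1/T$. The assertion follows from Plancherel's theorem. \qed

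\medskip
The next lemma reduces the non-existence statements to a bound for $w$.

\medskip
{\bf Lemma 4.3.} {\sl Let $(\la_n)$ be $\frac14$-regular with gauge $\varphi$, and let $X$ run through the large $\la_n$. Suppose that $T=T(X)$ satisfies \eqref{4-1} and $\varphi(X)\leq T^{1-\delta}$ for a fixed $\delta>0$, and that $\|w\|\ll T^{-L}$ for every $L$. Then the pair $(F,G)$ is trivial.}

\medskip
{\it Proof.} Let $X=\la_n$. If $n'\neq n$ and $|y_{n'}|\leq\rho$, then by \eqref{1-2}
\[
\tfrac12\leq|\varphi(\la_{n'})-\varphi(X)|\ll\varphi(X)|y_{n'}|,
\]
so $T|y_{n'}|\gg T^\delta$. Integrating \eqref{4-2} we get $\int w=a_n+O(T^{-L})$. Hence, by \eqref{4-1}, $a_n\ll\la_n^{-L}$ for every $L$. Since $n\ll\varphi(\la_n)$, the series $F$ converges absolutely on the whole plane and is bounded on vertical lines.

Now fix $\sigma$ so negative that the series $G(1-s)$ converges absolutely and $|H(\sigma+it)|\to\infty$ as $t\to+\infty$. Then $G(1-\sigma-it)\to0$ by \eqref{2-1}, and therefore
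\[
b_m=\lim_{V\to\infty}\frac1V\int_{t_0}^VG(1-\sigma-it)\mu_m^{1-\sigma-it}\dd t=0
\]
for every $m$. By \eqref{2-1}, $F$ vanishes as well. \qed

\medskip
We can already dispose of exponents larger than $d$. This case is classical in substance, see \cite{Bo},\cite{Ri}.

\medskip
{\bf Corollary 4.1.} {\sl A pair of degree $d$ is trivial if one of its two sequences of frequencies is $\frac14$-regular of exponent $\alpha>d$.}

\medskip
{\it Proof.} After interchanging we may assume that the sequence is $(\la_n)$. Take $T=X^\theta$ with $1/\alpha<\theta<1/d$. Then $Y\to0$, so the packet sum in Lemma 4.1 is empty and $\|w\|\ll T^{-L}$. By \eqref{2-3}, Lemma 4.3 applies. \qed

\section{Commutators}

This section does not involve Dirichlet series. Let $P_1,P_2$ be families of bounded self-adjoint operators, and write $\ad_jZ=iT[P_j,Z]$. A {\it Lie polynomial} is a fixed real linear combination of $P_1$, $P_2$ and their iterated brackets, the bracket being $iT[\cdot,\cdot]$. Lie polynomials are self-adjoint. For $0\leq u,v\leq1$ we define the unitary operators
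\begin{equation}\label{5-1}
E_1=e^{iTuP_1}, \qquad E_2=e^{iTvP_2}, \qquad g_0=E_2, \qquad g_{j+1}=E_1g_jE_1^{-1}g_j^{-1}.
\end{equation}

\medskip
{\bf Proposition 5.1.} {\sl Suppose that every Lie polynomial has norm $O(1)$. Fix $k,J\in\NN$ and put $R=\ad_1^kP_2$. Then, uniformly for $0\leq u,v\leq1$,}
\[
\|g_k-e^{iTu^kvR}\|\ll Tu^kv(u+v)+T(u+v)^J.
\]

\medskip
{\it Proof.} Define $Z_j=Z_j(u,v)$ by $\partial_vg_j=iTZ_jg_j$. Differentiating \eqref{5-1} we find
\begin{equation}\label{5-2}
Z_0=P_2, \qquad Z_{j+1}=E_1Z_jE_1^{-1}-g_{j+1}Z_jg_{j+1}^{-1}.
\end{equation}
Let $\mathfrak g$ be the free real Lie algebra on the letters $P_1,P_2$. We say that a family of operators $Z(u,v)$ {\it has expansion} $\widehat Z=\sum u^av^bM_{a,b}\in\mathfrak g[[u,v]]$ if, reading the $M_{a,b}$ as Lie polynomials,
\[
\Big\|Z-\sum_{a+b<J}u^av^bM_{a,b}\Big\|\ll_J(u+v)^J \qquad\text{for every $J$.}
\]
If $M$ is a Lie polynomial, the $J$-th derivative of $E_1ME_1^{-1}$ with respect to $u$ is $E_1(\ad_1^JM)E_1^{-1}$, which has norm $O(1)$. By Taylor's formula, $E_1ME_1^{-1}$ has expansion $e^{u\ad_1}M$. Conjugation by a unitary operator preserves the norm of a remainder. Hence, if $Z$ has expansion $\widehat Z$, then $E_1^{\pm1}ZE_1^{\mp1}$ has expansion $e^{\pm u\ad_1}\widehat Z$, and in the same way $E_2^{\pm1}ZE_2^{\mp1}$ has expansion $e^{\pm v\ad_2}\widehat Z$.

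By \eqref{5-2}, each $Z_j$ therefore has an expansion $\widehat Z_j$, with
\[
\widehat Z_0=P_2, \qquad \widehat Z_{j+1}=(e^{u\ad_1}-\widehat g_{j+1})\widehat Z_j.
\]
Here $\widehat g_j$ is obtained from the word $g_j$ on replacing $E_1,E_2$ by the formal series $e^{u\ad_1},e^{v\ad_2}$. The series $\widehat g_{j+1}$ becomes the identity if $u=0$ and also if $v=0$, so $\widehat g_{j+1}-1$ is divisible by $uv$. Consequently
\[
e^{u\ad_1}-\widehat g_{j+1}=u\,(\ad_1+\text{terms of positive degree in $u,v$}).
\]
It follows that $\widehat Z_k=u^k(\ad_1^kP_2+\text{terms of positive degree})$, and thus
\begin{equation}\label{5-3}
\|Z_k-u^kR\|\ll u^k(u+v)+(u+v)^J.
\end{equation}
Finally, $g_k=1$ for $v=0$, and
\[
\partial_v\big(e^{-iTu^kvR}g_k\big)=iTe^{-iTu^kvR}(Z_k-u^kR)g_k.
\]
The proposition follows on integrating in $v$ and using \eqref{5-3}. \qed

\section{An uncertainty principle}

We return to the setting of Section 4. Let $\varphi,\psi$ be gauges of exponents $\alpha,\beta$, and suppose that $Y\to\infty$. Fix a real $\chi\in C_c^\infty(\RR)$ equal to $1$ on $[-1,1]$, and define
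\[
p_1(y)=\chi(y)\frac{\varphi(Xe^y)}{\varphi(X)}, \qquad p_2(y)=\chi(y)\frac{\psi(Ye^{-y})}{\psi(Y)},
\]
\begin{equation}\label{6-1}
P_1=p_1(D), \qquad P_2=e^{-iT\Theta}p_2(D)e^{iT\Theta}.
\end{equation}
These operators are bounded and self-adjoint. For fixed $k\in\NN$ we write $R=\ad_1^kP_2$ and
\begin{equation}\label{6-2}
\kappa=\Big(-\frac1\alpha\Big)^k\prod_{j=0}^{k-1}\Big(\frac d\beta-j\Big).
\end{equation}
Note that $\kappa\neq0$ if $d/\beta\notin\NN$.

\medskip
{\bf Lemma 6.1.} {\sl Every Lie polynomial in the operators \eqref{6-1} has norm $O(1)$. Moreover, given $\ep>0$, if $\rho$ is sufficiently small then for every $L$}
\[
\|(R-\kappa)w\|\leq(\ep+o(1))\|w\|+O(T^{-L}).
\]

\medskip
{\it Proof.} By \eqref{1-2}, $p_1$ and $p_2$ converge to $\chi(y)e^{y/\alpha}$ and $\chi(y)e^{-y/\beta}$, uniformly together with each derivative. Hence the functions $\check p_2(x)=\frac1{2\pi}\int p_2(y)e^{-ixy}\dd y$ form a bounded set in the Schwartz space. The kernel of $P_2$ is $Te^{-iT(\Theta(\tau)-\Theta(\tau'))}\check p_2(T(\tau-\tau'))$, so $P_2=\Op(p)$ with
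\[
p(\tau,y)=\int\check p_2(x)\exp\Big(ixy-iT\Big(\Theta\big(\tau+\frac x{2T}\big)-\Theta\big(\tau-\frac x{2T}\big)\Big)\Big)\dd x.
\]
The exponent is purely imaginary. It differs from $ix(y-\Theta'(\tau))$ by a function of $\tau$ and $x$ which is $O(|x|^3T^{-2})$, together with each of its $\tau$-derivatives. Therefore $p$ is a symbol, and $p-p_2(y-\Theta'(\tau))$ is $O(T^{-2})$ together with each derivative. The first assertion now follows from \eqref{2-5} and \eqref{2-4}.

It also follows from \eqref{2-5} that the symbol of $R$ converges uniformly to a smooth function $R_\infty(\tau,y)$ independent of $\rho$. Near $(\tau,y)=(1,0)$ the limits of the symbols of $P_1$ and $P_2$ are $e^{y/\alpha}$ and $\tau^{d/\beta}e^{-y/\beta}$. In that region, therefore,
\[
R_\infty(\tau,y)=\Big(-\frac{e^{y/\alpha}}\alpha\Big)^ke^{-y/\beta}\,\frac{\partial^k}{\partial\tau^k}\tau^{d/\beta},
\]
and $R_\infty(1,0)=\kappa$. Take $\rho$ so small that $C_0|R_\infty-\kappa|\leq\ep$ for $|\tau-1|,|y|\leq3\rho$. Let $\chi_0$ be smooth with $0\leq\chi_0\leq1$, equal to $1$ on $[-2\rho,2\rho]$ and supported in $[-3\rho,3\rho]$. Then $w=\chi_0(\tau-1)w$, and Lemma 4.2 applied to $1-\chi_0$ gives $\|w-\chi_0(D)w\|\ll T^{-L}$. On the other hand, by \eqref{2-5} and \eqref{2-4} the operator $(R-\kappa)\chi_0(D)\chi_0(\tau-1)$ has norm at most $\ep+o(1)$. This proves the second assertion. \qed

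\medskip
We come to the main result of this section. The integer $\nu$ below equals $1$ in the proof of Theorem 1.2; it is needed only on the line $\alpha=d$.

\medskip
{\bf Proposition 6.1.} {\sl Let $d/\beta\notin\NN$, $k\in\NN$ and $\eta=2^{-k-4}$. Suppose that $T=T(X)$ satisfies \eqref{4-1}, that $Y\to\infty$, and that $\nu=\nu(X)\in\NN$. Put
\begin{equation}\label{6-3}
u=2\pi\nu\varphi(X)/T, \qquad v=2\pi\psi(Y)/T,
\end{equation}
and assume that

(i) $u,v\leq T^{-\delta}$ for a fixed $\delta\in(0,1)$;

(ii) $Tu^kv\to\pi/|\kappa|$;

(iii) $\dist(\nu\varphi(\la_n),\ZZ)\leq\eta$ if $|y_n|\leq1$, and $\dist(\psi(\mu_m),\ZZ)\leq\eta$ if $|y_m'|\leq1$.

\noindent
If $\rho$ is sufficiently small, then $\|w\|\ll T^{-L}$ for every $L$.}

\medskip
{\it Proof.} Let $E_1,E_2,g_k$ be given by \eqref{5-1}, \eqref{6-1} and \eqref{6-3}. At a centre $y_n$ of $w$ we have $Tup_1(y_n)=2\pi\nu\varphi(\la_n)$. If $|y-y_n|\leq T^{\delta/2-1}$, then $Tu(p_1(y)-p_1(y_n))\ll T^{-\delta/2}$ by (i), and so by (iii)
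\[
|e^{iTup_1(y)}-1|\leq2\pi\eta+o(1).
\]
Lemma 4.2 now gives the case $j=1$ of
\begin{equation}\label{6-4}
\|E_jw-w\|\leq(2\pi\eta+o(1))\|w\|+O(T^{-L}) \qquad (j=1,2).
\end{equation}
For $j=2$ we note that
\[
\|E_2w-w\|=\big\|(e^{iTvp_2(D)}-1)e^{iT\Theta}w\big\|
\]
and replace $e^{iT\Theta}w$ by the packet sum of Lemma 4.1. At its centres we have $Tvp_2(-y_m')=2\pi\psi(\mu_m)$, so the same argument applies.

By unitarity, \eqref{6-4} holds for $E_j^{-1}$ too. By induction, $g_k$ is a product of $3\cdot2^k-2$ factors $E_1^{\pm1},E_2^{\pm1}$. Since $3\cdot2^k\cdot2\pi\eta=3\pi/8<5/4$, the triangle inequality yields
\begin{equation}\label{6-5}
\|g_kw-w\|\leq\tfrac54\|w\|+O(T^{-L}).
\end{equation}

Next write $\Phi=Tu^kv$. By Lemma 6.1 we may apply Proposition 5.1, and we do so with $J>1/\delta$. In view of (i) and (ii) we get $\|g_k-e^{i\Phi R}\|\to0$. Moreover $e^{i\Phi\kappa}\to-1$, and since $R$ is self-adjoint
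\[
\|e^{i\Phi R}w-e^{i\Phi\kappa}w\|\leq\Phi\|(R-\kappa)w\|.
\]
Lemma 6.1 with $\ep=|\kappa|/(2\pi)$ therefore gives
\begin{equation}\label{6-6}
\|g_kw+w\|\leq\big(\tfrac12+o(1)\big)\|w\|+O(T^{-L}).
\end{equation}
From \eqref{6-5} and \eqref{6-6} we obtain $2\|w\|\leq(\frac74+o(1))\|w\|+O(T^{-L})$, which proves the proposition. \qed

\section{Conclusion of the proofs}

Condition (i) of Proposition 6.1 implies that $\varphi(X)\leq T^{1-\delta}$. By Lemma 4.3, a pair with $\frac14$-regular frequencies is therefore trivial as soon as the hypotheses of that proposition can be met, with the corresponding gauges, for all large $X$.

\medskip
{\it Proof of Theorem 1.2.} By Corollary 4.1 we may assume that $\alpha,\beta<d$, and after interchanging that $\alpha\leq\beta$. Then $d/2<\beta<d$, so $d/\beta\notin\NN$. By \eqref{1-3} we have $k(\alpha+\beta-d)>\alpha$, and hence $k\beta>\alpha+k(d-\alpha)\geq d$. Take $\nu=1$ and put
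\[
\theta=\frac{k\beta-\alpha}{\alpha(k\beta-d)}>\frac1\alpha>\frac1d.
\]
Let $T=X^{\theta'}$ with $|\theta'-\theta|\leq\ep$, where $\ep>0$ is small and fixed. Then $Y=qX^{d\theta'-1}\to\infty$, and by \eqref{2-3}
\[
u=X^{1/\alpha-\theta'+o(1)}, \qquad v=X^{(d\theta'-1)/\beta-\theta'+o(1)}, \qquad Tu^kv=X^{(\theta-\theta')(k-d/\beta)+o(1)},
\]
uniformly in $\theta'$. For $\theta'=\theta$ the main terms of the first two exponents are
\[
-\frac{d-\alpha}{\alpha(k\beta-d)} \qquad\text{and}\qquad -\frac{k(\alpha+\beta-d)-\alpha}{\alpha(k\beta-d)}.
\]
Both are negative, so condition (i) of Proposition 6.1 holds throughout the range if $\ep$ is small. The quantity $Tu^kv$ is continuous in $\theta'$. It tends to $\infty$ for $\theta'=\theta-\ep$ and to $0$ for $\theta'=\theta+\ep$. Hence for each large $X$ we can choose $\theta'$ so that $Tu^kv=\pi/|\kappa|$, which is (ii). Finally, (iii) follows from $\eta$-regularity, since $X,Y\to\infty$. Thus the pair is trivial. \qed

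\medskip
The link between summation formulae and pairs is the following form of Hecke's argument \cite{He}.

\medskip
{\bf Lemma 7.1.} {\sl Let $(r_j)$ and $(r_j')$ be $\frac14$-regular sequences. Let $\mm$ be a summation formula in $\RR^N$ such that, apart from the origin, $\mm$ and $\widehat\mm$ are supported on the spheres $|x|=r_j$ and $|\xi|=r_j'$ respectively. Then there is a nontrivial pair of degree $2$ with frequencies $r_j^2$ and $r_j'^{\,2}$.}

\medskip
{\it Proof.} For a homogeneous harmonic polynomial $P$ of degree $\ell$, let $a_j$ and $b_j$ be the integrals of $P$ over the $j$-th spheres with respect to $\mm$ and $\widehat\mm$. Let $a_0$ and $b_0$ be the contributions of the origin. Such polynomials span a dense subspace of the continuous functions on a sphere. So if $a_j=0$ for all $j\geq1$ and all $P$, then $\mm$ is a point mass at the origin and $\widehat\mm$ has full support, which is excluded. We fix $P$ with $a_j\neq0$ for some $j\geq1$.

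By \eqref{2-3}, $r_{j+1}-r_j\gg r_j^{-c}$ for some $c>0$. Testing the tempered distribution $\mm$ against $P$ times a radial bump around the $j$-th sphere, we find that $a_j\ll r_j^{O(1)}$, and similarly for $b_j$. Put $h=\ell+N/2$. For $z>0$, the Fourier transform of $P(x)e^{-\pi|x|^2/z}$ is $(-i)^\ell z^hP(\xi)e^{-\pi z|\xi|^2}$. Hence, with $r_0=r_0'=0$,
\[
\sum_{j\geq0}a_je^{-\pi r_j^2z}=i^\ell z^{-h}\sum_{j\geq0}b_je^{-\pi r_j'^{\,2}/z}.
\]
Let $F(s)=\sum_{j\geq1}a_jr_j^{-2s}$ and $G_0(s)=\sum_{j\geq1}b_j(r_j')^{-2s}$. Splitting the Mellin transform at $z=1$ in the usual way, we obtain
\[
\pi^{-s}\Gamma(s)F(s)=i^\ell\pi^{s-h}\Gamma(h-s)G_0(h-s),
\]
both sides being holomorphic for $t\geq1$ and bounded there in vertical strips. Thus $\big(F(s),G_0(s+h-1)\big)$ is the required pair. \qed

\medskip
{\it Proof of Theorem 1.1.} Suppose first that a nontrivial pair exists and that $\alpha+\beta>d$. A regular sequence is $\eta$-regular for every $\eta>0$. So by Theorem 1.2 one of the exponents equals $d$, and after interchanging we may assume that $\alpha=d$. We have to show that $d/\beta\in\NN$.

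Assume the contrary. Fix an integer $k>d/\beta$ and a small $\ep>0$. Take $T=X^{(1+\ep)/d}$, so that $Y=qX^\ep$, and
\[
\nu=\Big\lfloor\frac T{2\pi\varphi(X)}\big(2|\kappa|\psi(Y)\big)^{-1/k}\Big\rfloor=X^{\ep(1/d-1/(k\beta))+o(1)}.
\]
Since $\nu\to\infty$, we have $Tu^kv=2\pi\psi(Y)u^k\to\pi/|\kappa|$, which is condition (ii) of Proposition 6.1. Further,
\[
u=X^{-\ep/(k\beta)+o(1)} \qquad\text{and}\qquad v=X^{\ep/\beta-(1+\ep)/d+o(1)},
\]
so (i) holds if $\ep$ is small. By regularity there is $c>0$ such that $\dist(\nu\varphi(\la_n),\ZZ)\ll X^{\ep/d-c}$ for $|y_n|\leq1$, and $\dist(\psi(\mu_m),\ZZ)\to0$ as $m\to\infty$. Hence (iii) holds if $\ep<cd$. The pair is therefore trivial, a contradiction.

We turn to existence. In case (ii) of the theorem, take $F(s)=G(s)=\zeta(ds-\frac{d-1}2)$. This is a pair of degree $d$, and its frequencies $n^d$ are regular of exponent $d/l$ for every $l\in\NN$, with gauge $x^{l/d}$.

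In case (i) we use the following result from Section 2.3 of \cite{KNS}. Let $p,p'>1$ with $1/p+1/p'=1$. Let $(x_j)_{j\in\ZZ}$ and $(\xi_j)_{j\in\ZZ}$ be increasing sequences, unbounded in both directions, with
\[
\limsup_{|j|\to\infty}|x_j|^{p-1}(x_{j+1}-x_j)<\tfrac12, \qquad \limsup_{|j|\to\infty}|\xi_j|^{p'-1}(\xi_{j+1}-\xi_j)<\tfrac12.
\]
Then there is a summation formula in $\RR$ with $\mm$ supported on $\{x_j\}$ and $\widehat\mm$ on $\{\xi_j\}$.

If $\alpha+\beta\leq d$ and $A>0$ is small, these hypotheses hold with $p=d/\alpha$ for the points $\pm Aj^{\alpha/d}$ and $\pm Aj^{\beta/d}$. Lemma 7.1, followed by a dilation with $c=d/2$, gives a nontrivial pair of degree $d$ with frequencies $A^dj^\alpha$ and $A^dj^\beta$. \qed

\medskip
{\it Proof of Corollary 1.1.} The sequence $\lfloor n^c\rfloor$ is regular of exponent $c$ with gauge $x^{1/c}$. This is clear for $c=1$, and for $c>1$ it follows from $\lfloor n^c\rfloor^{1/c}-n\ll n^{1-c}$. In the polynomial case the leading coefficient is positive, since the argument of Lemma 4.3 shows that $F$ is not a Dirichlet polynomial. The positive values of the polynomial are then regular of exponent $c$, the gauge being its inverse function. Now apply Theorem 1.1 to the pair $(F,\overline F)$ with $\alpha=\beta=c$. \qed

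\medskip
{\it Proof of Corollary 1.2.} If $\varphi$ is a gauge of exponent $\alpha$, then $\varphi(\sqrt x)$ is a gauge of exponent $2\alpha$. By Lemma 7.1, such a summation formula would give a nontrivial pair of degree $2$ with $\eta$-regular frequencies of exponents $2\alpha$ and $2\beta$. The numbers in \eqref{1-3} do not change when $\alpha,\beta,d$ are all doubled, so this contradicts Theorem 1.2. \qed

\medskip
{\it Proof of Corollary 1.3.} Suppose that $\mm$ exists. Lemma 7.1 and Theorem 1.1 give $\alpha=1$ and $\beta=1/l$ with $l\in\NN$. Thus $\mm$ is supported on $A\ZZ$, and $\widehat\mm$ has period $1/A$. Having locally finite support, $\widehat\mm$ is a finite linear combination of translates of a Dirac comb.

Let $\xi/A$ lie in the support of $\widehat\mm$, and put $M=(AB)^{-l}$. By periodicity, $M(j+\xi)^l\in\ZZ$ for all $j\in\ZZ$. An integer-valued polynomial has rational coefficients, so $\xi=a/b$ with coprime integers $a,b$. Taking $j=0$ and $j=1$, we see that $Mb^{-l}a^l$ and $Mb^{-l}(a+b)^l$ are integers. As $a$ and $a+b$ are coprime, $Mb^{-l}\in\ZZ$, and hence $M\in\NN$.

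Conversely, if $M\in\NN$ then $j/A=B(Mj^l)^{1/l}$ for all $j\geq0$. So Poisson's formula for the lattice $A\ZZ$ has the required nodes. \qed

\end{document}
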